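\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fI}{\mathfrak I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\underline 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Just infinite modular Lie algebras of finite width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thin Lie algebras and graded Lie algebras of maximal class are examples of
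just infinite graded Lie algebras of finite width. We prove a structure
theorem for all Lie algebras with these two properties, over an arbitrary
field of positive characteristic. In large degrees such an algebra agrees
either with a loop algebra of a finite-dimensional Lie algebra or, for every
$m$, with the tensor product of a Lie algebra and a truncated polynomial ring
in $m$ indeterminates. In particular, the hereditarily just infinite ones agree
in large degrees with loop algebras of simple Lie algebras. We deduce that
every thin Lie algebra is periodic or is built from a Lie algebra of maximal
class, and that non-analytic pro-$p$ groups of finite width and obliquity zero
have eventually periodic lower central factors.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A graded Lie algebra
\[
L=\bigoplus_{i=1}^{\infty}L_i
\]
over a field $\F$ has \emph{finite width} if the dimensions of its homogeneous
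components are bounded. It is \emph{just infinite} if it has infinite dimension
and every nonzero graded ideal has finite codimension. The ideals
$L_{\ge n}=\bigoplus_{i\ge n}L_i$ are its \emph{tails}, and $L$ is
\emph{hereditarily just infinite} if all its tails are just infinite. Two graded
Lie algebras will be called \emph{commensurable} if they have isomorphic tails.
Infinite-dimensional graded Lie algebras of maximal class~\cite{CMN} and thin
Lie algebras~\cite{CMNS} are just infinite of finite width, because each of
their nonzero graded ideals lies between two consecutive tails.

Shalev and Zelmanov~\cite{SZ97,SZ99} raised the problem of describing all just
infinite graded Lie algebras of finite width. In characteristic zero they
conjectured that, up to commensurability, only soluble algebras, loop algebras
and the Witt algebra occur. In positive characteristic there are many more
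examples, and those found so far are of two kinds.

The first kind consists of loop algebras of finite-dimensional Lie algebras
with a cyclic grading. Shalev~\cite{Sha} obtained insoluble algebras of maximal
class in this way. Avitabile and Mattarei~\cite{AM} obtained thin Lie algebras
from Albert-Zassenhaus algebras, with the type of the third diamond any
prescribed scalar outside the prime field. Thus, over an infinite field, the
examples already come in continuous families. The second kind consists of
algebras which contain truncated polynomial rings in arbitrarily many
indeterminates. They arise from repeated \emph{inflation} of algebras of maximal
class~\cite{CMN}, and from self-similar constructions such as that
of~\cite{MP}.

Complete descriptions are known for the algebras of maximal
class~\cite{CN,Jur} and for the Nottingham algebras with $p>3$ and second diamond
in degree greater than five~\cite{ACM}. They rest on extensive commutator
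calculations in the presence of specific relations of low degree. The algebras
which are assumed to be periodic were studied in~\cite{GMS}. These results
leave open why a narrow Lie algebra should come from a finite-dimensional one,
and whether there are examples of a third kind.

The main goal of this paper is to show that there is no third kind. Write
$\cO(m;\one)$ for the truncated polynomial ring
$\F[x_1,\dots,x_m]/(x_1^p,\dots,x_m^p)$. Theorem~\ref{thm:main} states that a
just infinite graded Lie algebra $L$ of finite width, over any field of
characteristic $p>0$, satisfies one of the following:
\begin{itemize}
\item[(i)] $L$ is commensurable with a loop algebra of a finite-dimensional Lie
algebra, which is abelian or has the form $S\otimes\cO(m;\one)$ with $S$ simple
and $m\ge0$;
\item[(ii)] for every $m$, the algebra $L$ is commensurable with
$S_m\otimes\cO(m;\one)$ for some graded Lie algebra $S_m$.
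\end{itemize}
In particular, if $L$ is hereditarily just infinite then it is commensurable
with a loop algebra of a finite-dimensional simple Lie algebra. This is a
modular counterpart of the conjecture of Shalev and Zelmanov. No prime is
excluded, and the classification of simple modular Lie algebras is not used.

We outline the contents of the paper. Section~\ref{sec:prelim} is preliminary.
In Section~\ref{sec:centroid} we use a version of Block's theory of
differentiably simple rings~\cite{Blo} to reduce the theorem to showing that a
non-periodic, hereditarily just infinite algebra cannot exist. Such an algebra
is studied in the next three sections. In Section~\ref{sec:modules} we prove a
unique continuation property for operators on its modules. In
Section~\ref{sec:negative} we adjoin to it operators of negative degree while
keeping the width finite. The structure constants may take infinitely many
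values, so we cannot wait for a pattern to repeat; we use valuations to
specialize one part of a module to another instead. In Section~\ref{sec:rep} we
truncate $p$-th powers to obtain two commuting operators, and their spectral
curve yields a finite-dimensional representation, hence a contradiction.

In Section~\ref{sec:thin} we return to thin Lie algebras, and show that in
case~(ii) the algebras $S_m$ come from Lie algebras of maximal class. That case
cannot occur for pro-$p$ groups. We conclude that the periodicity observed in
examples of narrow pro-$p$ groups (see~\cite{KLP,BGJMS}) holds for all
non-analytic groups of finite width and obliquity zero.

\section{Tails, limits and loop algebras}\label{sec:prelim}

From now on $\F$ has characteristic $p>0$, and $L$ is a just infinite graded Lie
algebra of finite width over $\F$. Modules are graded over $\Z$, and ideals and
submodules are graded. The \emph{width} of a graded space $V$ is
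$\sup_i\dim V_i$, its \emph{shifts} are given by $V[n]_i=V_{i+n}$, and $V^*$ is
its graded dual. A \emph{window} of length $\ell$ is a sum of $\ell$ consecutive
components. We write $\Hom(V,W)$ for the direct sum, over all $n$, of the spaces
of all linear maps of degree $n$. If $V$ and $W$ are $L$-modules then so is
$\Hom(V,W)$, with $a\cdot\xi=a\xi-\xi a$. For $u$ in the enveloping algebra
$U=\bigoplus_sU_s$ of $L$, with antipode $u\mapsto\check u$, we have
\begin{equation}\label{eq:hopf}
u\cdot\xi=\sum u_{(1)}\,\xi\,\check u_{(2)},\qquad
\xi u=\sum u_{(1)}\,(\check u_{(2)}\cdot\xi).
\end{equation}

Since $[L,L]$ has finite codimension, $L$ is finitely generated, say in degrees
at most $d$. Consequently, a module without nonzero invariants has no zero
window of length $d$ above a nonzero component. It follows that
\begin{equation}\label{eq:chain}
\parbox{0.85\textwidth}{a chain of submodules of a module of width $w$ has at
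most $dw$ nonzero factors without nonzero invariants.}
\end{equation}
We call $L$ \emph{virtually abelian} if it has an abelian tail. Otherwise every
tail is finitely generated, is not nilpotent, and has zero centralizer.

\begin{lemma}\label{lem:tail}
Suppose that $L$ is not virtually abelian, and let $M$ be a module without
nonzero invariants. If a homogeneous $a\in L$ annihilates a tail of $M$, then
$aM=0$.
\end{lemma}

\begin{proof}
Otherwise $aM_{\ge j}=0$ and $av\ne0$ for some $j$ and some $v\in M_{j-1}$. The
ideal $Q$ generated by $a$ annihilates $M_{\ge j}$, and so $b\mapsto bv$ is a
homomorphism $Q\to M$ of $L$-modules. Its image has infinite dimension, hence
its kernel is zero. The kernel contains $[Q,Q]$, so $Q$ is abelian, a
contradiction.
\end{proof}

A module $V$ is \emph{just infinite} if its tails are nonzero and every nonzero
submodule contains one of them. A \emph{germ} is a linear map defined on a tail,
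two such maps being identified if they agree on a tail. For a tail $T$ of $L$
(possibly $L$ itself) we write $E_T(V)$ for the graded algebra spanned by the
homogeneous germs $V\to V$ which commute with $T$. A nonzero homogeneous germ of
a homomorphism between just infinite modules is invertible. Hence, if $V$ is just
infinite of finite width, then $E_L(V)$ is a graded division algebra with
finite-dimensional components. We call $V$ \emph{periodic} if $E_L(V)$ is not
concentrated in degree zero, and we call $L$ periodic if its adjoint module is.

\begin{lemma}\label{lem:clifford}
Suppose that $L$ is not virtually abelian. Let $V$ be a faithful just infinite
module of finite width, and $T$ a tail of $L$. There is a just infinite
$T$-module $S$ such that a tail of $V$ has a finite filtration by $T$-submodules
whose factors are nonzero submodules of shifts of $S$. If $S$ is not periodic,
then $E_T(V)$ has finite dimension.
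\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tail} the $L$-submodule $TV_{\ge0}$ is nonzero. Hence
$V_{\ge0}$ is a finitely generated $T$-module, and has a just infinite quotient
$\varphi\colon V_{\ge0}\to S$. Let $I_j$ consist of the $v\in V_{\ge0}$ such that
$\varphi(uv)=0$ for all products $u$ of at most $j$ elements of $L$. Because $T$
is an ideal, $I_j$ is a $T$-submodule. The maps $v\mapsto\varphi(uv)$, where $u$
runs over the products of $j$ elements from a homogeneous basis of a complement
of $T$, are $T$-linear on $I_{j-1}$. They embed $I_{j-1}/I_j$ in a finite direct
sum of shifts of $S$. By~\eqref{eq:chain} applied to $T$ we have $I_{j-1}=I_j$
for some $j$. Then $I_j$ is an $L$-submodule containing no tail, and so is zero.
Refining the chain gives the filtration. The last assertion follows by induction
along it.
\end{proof}

We use compactness in the following form. Given modules $M^{(t)}$ of bounded
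width over extension fields $k^{(t)}$ of $\F$, and an ultrafilter on the index
set, their \emph{limit} is the module whose component of degree $i$ is the
ultraproduct of the spaces $M^{(t)}_i$. Its field of scalars is the ultraproduct
of the $k^{(t)}$. Linear maps of a fixed degree have limits too. Any first-order
condition on finitely many components passes to the limit. A limit
\emph{centred at} degrees $j_t$ is a limit of the shifts $M^{(t)}[j_t]$.
Ultrafilters on sequences are always non-principal.

\begin{definition}
The \emph{loop algebra} of a finite-dimensional Lie algebra
$S=\bigoplus_{i\in\Z/N\Z}S_i$ is the subalgebra
$\bigoplus_{i>0}S_{\bar\imath}\otimes t^i$ of $S\otimes\F[t]$.
\end{definition}

If $L$ is not virtually abelian then $E_T(L)$ is commutative. In fact,
$\xi\eta[a,b]=[\eta a,\xi b]=\eta\xi[a,b]$ for $\xi,\eta\in E_T(L)$ and $a,b$ of
large degree, and these brackets span a tail. The next result is essentially
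known (compare~\cite{GMS}). We use Block's theorem~\cite{Blo}: a non-abelian
finite-dimensional Lie algebra with no nonzero proper ideal invariant under all
derivations is isomorphic with $S\otimes\cO(m;\one)$, where $S$ is simple and
$m\ge0$.

\begin{prop}\label{prop:periodic}
If $L$ is virtually abelian then it is periodic. If $L$ is periodic then it is
commensurable with a loop algebra of a Lie algebra which is abelian or has the
form $S\otimes\cO(m;\one)$ with $S$ simple. If $L$ is also hereditarily just
infinite, that Lie algebra can be taken simple.
\end{prop}

\begin{proof}
If $L$ is virtually abelian and $a\in L$ is homogeneous, then
$(\ad a)^{p^j}\in E_L(L)$ for large $j$. Were all these germs zero, the germs of
$\ad L$ would generate a finite-dimensional algebra by the
Poincar\'e-Birkhoff-Witt theorem. This is impossible, as $L$ has no nonzero
invariants.

Now let $t\in E_L(L)$ be nonzero and homogeneous of least positive degree $N$.
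The bracket is $\F[t]$-bilinear on a tail of $L$. Inverting $t$ on that tail
gives a Lie algebra $L_\infty$, free of finite rank over $\F[t^{\pm1}]$. Thus $L$
is commensurable with the loop algebra of $\tilde S=L_\infty/(t-1)L_\infty$,
which is graded over $\Z/N\Z$, and is abelian if $L$ is virtually abelian.
Otherwise $K=E_L(L)$ equals $K_0[t^{\pm1}]$, with $K_0$ a field. The module
$L_\infty$ is graded simple over the algebra generated by $L$ and $t^{\pm1}$,
with commutant $K$. By the density theorem that algebra acts as
$\End_K(L_\infty)$. Hence $\tilde S$ is a simple $L$-module, and Block's theorem
applies.

If $L$ is hereditarily just infinite, the $E_T(L)$ form an increasing chain of
graded fields acting on $L_\infty$, and the chain stabilizes. Replace $L$ with a
tail in the stable range. Then $\tilde S$ is a simple module for every tail, and
a sufficiently deep tail acts on it by inner derivations.
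\end{proof}

\section{The virtual centroid}\label{sec:centroid}

In this section $L$ is not virtually abelian. For a just infinite module $V$ of
finite width set $\cC(V)=\bigcup_TE_T(V)$, where $T$ runs over the tails of $L$.
Then $L$ acts on $\cC(V)$ by derivations. We call $\cC(L)$ the \emph{virtual
centroid} of $L$.

Suppose that every $E_T(V)$ has finite dimension, and that $K=E_L(V)$ is
commutative, hence a field. Let $L_p$ be the $K$-span of the germs on $V$ of the
powers $a^{p^j}$, for $a\in L$ homogeneous and $j\ge0$. It is a graded restricted
Lie algebra, by Jacobson's formula.

\begin{lemma}\label{lem:commutant}
Under these assumptions $\cC(V)=K[x_1,x_2,\dots]/(x_1^p,x_2^p,\dots)$, for a
finite or infinite sequence of homogeneous elements $x_i$ of degrees $-d_i$,
where $0<d_1\le d_2\le\cdots$. Each subalgebra $\cO_m=K[x_1,\dots,x_m]$ is
$L$-invariant, and the stabilizer $H$ in $L_p$ of its maximal ideal $\m$ has
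codimension $m$.
\end{lemma}

\begin{proof}
Every nonzero submodule of $\cC(V)$ contains a nonzero finite-dimensional one,
whose top component consists of invariants. Hence $\cC(V)$ has no elements of
positive degree, and its component of degree zero is $K$. Let
$\varepsilon\colon\cC(V)\to K$ be the projection. The map sending $\xi$ to
$u\mapsto\varepsilon(u\cdot\xi)$ embeds $\cC(V)$ in the convolution algebra
$\Hom_\F(U,K)$. Therefore $\cC(V)$ is commutative, with finite-dimensional
components. Its $p$-th powers are invariant, so they vanish in negative degrees.
Choose a minimal homogeneous generating system $x_1,x_2,\dots$ of the $K$-algebra
$\cC(V)$, with $d_1\le d_2\le\cdots$. Since $L$ raises degrees, it preserves each
$\cO_m$.

Let $\partial_1,\dots,\partial_s$ be a homogeneous basis of a complement of $H$
in $L_p$. Write $\partial^\alpha=\partial_1^{\alpha_1}\cdots\partial_s^{\alpha_s}$,
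where $0\le\alpha_i<p$. By the usual straightening argument,
\begin{equation}\label{eq:straight}
\text{the associative algebra generated by $L_p$ is spanned by the }
h_1\cdots h_n\partial^\alpha
\end{equation}
with $n\ge0$ and $h_i\in H$. By the Leibniz rule,
\[
\tau(f)=\sum_\alpha\varepsilon(\partial^\alpha\cdot f)\,X^\alpha/\alpha!
\]
defines a homomorphism $\cO_m\to K[X_1,\dots,X_s]/(X_1^p,\dots,X_s^p)$. It is
injective by~\eqref{eq:straight}. It is surjective because the functionals
$f\mapsto\varepsilon(\partial_i\cdot f)$ on $\m$ are independent. Minimality of
the generators gives $s=m$.
\end{proof}

\begin{prop}\label{prop:block}
Suppose that $L$ is not periodic. Then Lemma~\ref{lem:commutant} applies to
$V=L$. For each of the subalgebras $\cO_m$, the algebra $L$ is commensurable with
$S\otimes_K\cO_m$, where $S=L/\m L$ in large degrees.
\end{prop}

\begin{proof}
Since $E_T(L)$ is commutative, its $p$-th powers lie in $E_L(L)$. So its
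homogeneous elements of nonzero degree are nilpotent. Suppose that one of them,
$\xi\ne0$, has positive degree. By Lemma~\ref{lem:clifford} there are finitely
many homogeneous $\xi_i\in U\cdot\xi$ such that $W=\sum_i\xi_iL$ contains, in
large degrees, the image of any given element of $U\cdot\xi$. Then a tail of $W$
is an ideal of $L$, so $W=L$ in large degrees. This is absurd, because the
$\xi_i$ commute and are nilpotent. Thus $E_T(L)$ has no elements of positive
degree. It follows that the simple factor in Lemma~\ref{lem:clifford} is not
periodic: otherwise we could map the top factor of the filtration to the bottom
one by germs of arbitrarily large degree. Hence $E_T(L)$ has finite dimension.

A tail of $L$ commutes with $\cO_m$, so the projection $\pi\colon L\to S$ is a
homomorphism of Lie algebras in large degrees. The $\partial_i$ act as
derivations, and so
\begin{equation}\label{eq:taylor}
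\theta(v)=\sum_\alpha\pi(\partial^\alpha v)\otimes X^\alpha/\alpha!
\end{equation}
is a homomorphism on a tail, with $\theta(fv)=\tau(f)\theta(v)$ for $f\in\cO_m$.
Here $X_i$ has degree $-\deg\partial_i$. Since $\theta$ agrees with $\pi$ modulo
the nilpotent ideal $\m$, it is surjective in large degrees. Since $H$ preserves
$\m L$, the kernel of $\theta$ is an ideal of $L$ by~\eqref{eq:straight}. It
contains no tail, and hence is zero.
\end{proof}

If $L$ is not periodic and $\cC(L)$ has infinite dimension,
Proposition~\ref{prop:block} gives case~(ii) of the Introduction. The remaining
possibility leads to the following situation.

\medskip\noindent\textbf{Hypothesis (H).} \emph{The field $\F$ is algebraically
closed. For every extension $k$ of $\F$, every tail $T$ of $L_k=L\otimes k$ is
just infinite, and $E_T(L_k)=k$.}

\begin{prop}\label{prop:reduction}
If $L$ is not periodic and $\cC(L)$ has finite dimension, then some graded Lie
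algebra of finite width in characteristic $p$ satisfies \textup{(H)}.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:block} with $\cO_m=\cC(L)$, and let $z$ span the
socle of $\cO_m$. In large degrees multiplication by $z$ identifies $S$ with
$zL$. Let $T$ be a deep tail of $L$, and $\eta\in E_T(S)$. Then $z\eta\pi$ is an
element of $\cC(L)$ annihilated by $\m$, whence $\eta\in K$. Now $zL$ inherits a
filtration from Lemma~\ref{lem:clifford}. If this had more than one factor, a
germ from the top factor to the bottom one would be a nonzero, non-invertible
element of $E_T(S)$. So there is only one factor. Moreover, $zL$ has no nonzero
$T$-invariants for any $T$. Therefore a tail $L'$ of $S$ is a hereditarily just
infinite Lie algebra over $K$, with $E_T(L')=K$ for all its tails $T$.

These properties persist under any field extension $k/K$. The second one does
because tails are finitely generated. For the first, take a nonzero homogeneous
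element $v=\sum_iv_i\otimes c_i$ of a given ideal of $T_k$ with as few terms as
possible. For homogeneous $u\in U(T)$, minimality shows that $uv_1=0$ implies
$uv=0$. Hence $uv_1\mapsto uv_i$ defines an element of $E_T(L')=K$, and so the
ideal contains a tail. Now extend scalars to the algebraic closure of $K$.
\end{proof}

\section{Modules of a hereditarily just infinite Lie algebra}\label{sec:modules}

From here until the statement of Theorem~\ref{thm:main} we assume (H), aiming at
a contradiction. In particular $L$ is not virtually abelian. Modules are now
defined over algebraically closed extensions $k$ of $\F$, which may vary, and we
write $L$ for $L_k$ when convenient. Note first that
\begin{equation}\label{eq:nonlinear}
\parbox{0.85\textwidth}{no tail $T$ acts faithfully and $k[t]$-linearly on a
graded free $k[t]$-module $P$ of finite rank, where $\deg t>0$.}
\end{equation}
Indeed, the subspaces $t^jT$ of $\End_{k[t]}(P)$ would be distinct shifts of the
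non-periodic just infinite module $T$. Their sum would be direct,
contradicting~\eqref{eq:chain}.

\begin{lemma}\label{lem:small}
If $V$ is a faithful just infinite module of finite width, then $\cC(V)$ has
finite dimension. In particular, $V$ is not periodic.
\end{lemma}

\begin{proof}
Let $T$ and $S$ be as in Lemma~\ref{lem:clifford}. Then $T$ acts faithfully on
every tail of $S$, for otherwise a deeper tail of $L$ would act nilpotently on a
tail of $V$, against Lemma~\ref{lem:tail}. By~\eqref{eq:nonlinear} $S$ is not
periodic. Thus Lemma~\ref{lem:commutant} applies, with $K=k$. Suppose that
$\cO=\cC(V)$ has infinite dimension, and let $w$ be the width of $V$. Call
\emph{weight} the negative of the degree. The socle of $\cO_m$ is spanned by
$z_m=(x_1\cdots x_m)^{p-1}$, of weight $e_m=(p-1)(d_1+\dots+d_m)$.

If $v_1,\dots,v_n$ have large degree and the $z_mv_i$ are independent, then
$\sum_i\cO_mv_i$ is a free $\cO_m$-module of rank $n$. Hence $\cO$ has width at
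most $w$, and the components of $z_mV$ have average dimension at most $w/p^m$.
If a tail $T$ annihilated $\cO$, then $z_mV$ would be a $T$-module in large
degrees, and for large $m$ it would contain nonzero $T$-invariants. These would
generate a tail of $V$ annihilated by $T$, which is impossible. So $L$ acts
faithfully on $\cO$.

We claim that $|d_{i+1}-e_i|\le C$ for some constant $C$. Every homogeneous
element of positive weight is moved by some generator of $L$. Applied to
$x_{i+1}$ this gives $d_{i+1}\le e_i+d$. It also shows that any $d$ consecutive
integers in $[0,e_i]$ include a weight of $\cO_i$. Choose an interval
$I\subseteq[0,c]$ of $d$ weights carrying the largest possible number $\mu$ of
monomials. For large $i$ these monomials lie in $\cO_i$. If $d_{i+1}+c\le e_i$,
then $d_{i+1}+I$ carries their $\mu$ products with $x_{i+1}$, and also a monomial
of $\cO_i$. This contradicts the choice of $\mu$, and the claim follows.

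The tail $T=L_{>d_m}$ acts $\cO_m$-linearly on $\cO$. The kernel of its action on
$\cO/(x_1,\dots,x_m)$ is a nilpotent ideal of $T$, and so is zero. Let $W$ be the
set of weights of the monomials in $x_{m+1},x_{m+2},\dots$. Since $\cO$ has width
at most $w$, the set $W$ has upper density at most $w/p^m$. If $0\ne a\in T_n$,
then for some $i>m$ the element $a\cdot x_i$ involves a monomial in
$x_{m+1},\dots,x_{i-1}$, of weight $d_i-n$. The complementary monomial in those
indeterminates has weight $e_{i-1}-e_m-d_i+n$. Hence $n\in e_m+[-C,C]+W$. So the
degrees occurring in $T$ have upper density at most $(2C+1)w/p^m$. For large $m$
this is less than $1/d$, a contradiction.
\end{proof}

Fix a nonzero homogeneous $a\in L$ and a bound on the width. There is $\ell$ such
that, in any module $M$ without nonzero invariants, $aM_j\ne0$ implies that $a$
is nonzero on every window of length $\ell$ above degree $j$. Otherwise a limit
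would contradict Lemma~\ref{lem:tail}. Call $M$ \emph{regular} if it is nonzero,
has no nonzero invariants, and satisfies $LM=M$. Then $M^*$ is regular too. So if
$M$ is regular and faithful, $a$ is nonzero on all windows of a certain length.
Consequently, a limit of faithful regular modules of bounded width is faithful
and regular.

\begin{definition}
A regular module $M$ is \emph{$r$-uniform} if $U_sv=M_{i+s}$ for all $i$, all
nonzero $v\in M_i$, and all $s\ge r$.
\end{definition}

\begin{lemma}\label{lem:uniform}
There is a faithful $r$-uniform module of finite width, for some $r$.
\end{lemma}

\begin{proof}
Set $\delta(M)=\lim_n\sup_i\frac1n\dim(M_{i+1}\oplus\dots\oplus M_{i+n})$. Let
$\delta_0$ be the infimum of $\delta$ over the faithful modules of finite width
without nonzero invariants; $L$ itself is one of them. Choose such a module $M$
with $\delta(M)<\delta_0+1/d$. Choose homogeneous $a_t\in L_{\ge t}$, defined over
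$\F$, and $v_t\in M$ with $a_tv_t\ne0$. Any fixed $a_s$ acts nontrivially on
$Uv_t$ for large $t$, because $a_t$ lies in the ideal generated by $a_s$. Hence a
limit of the $Uv_t$, centred at sufficiently large degrees, is faithful and
regular. As $\delta$ does not increase, we may assume that $M$ is regular.

If $M$ is not $r$-uniform for any $r$, there are nonzero $v_t\in M_{i_t}$ and
$s_t\to\infty$ with $U_{s_t}v_t\ne M_{i_t+s_t}$. Centre at
$i_t+\lfloor s_t/2\rfloor$, and let $M''\subseteq M'$ be the limits of
$Uv_t\subseteq M$. Neither $M''$ nor $M'/M''$ has a zero window of length $d$;
for the latter this follows from $LM=M$. So $M''$ and $(M'/M'')^*$ both have
$\delta<\delta_0$. They have no nonzero invariants, and so a tail $T$ annihilates
both. Then $[T,T]$ annihilates the faithful module $M'$, a contradiction.
\end{proof}

Fix $r$ as in Lemma~\ref{lem:uniform}, and a bound $w$ for the widths of that
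module and of $L$. Let $\cX$ be the class of all faithful $r$-uniform modules of
width at most $w$. It is closed under shifts, duals, limits and extension of
scalars. Its members are just infinite, so Lemma~\ref{lem:small} applies to them.

\begin{lemma}[Unique continuation]\label{lem:UC}
Let $M,M'\in\cX$, and let $\xi\in\Hom(M,M')$ be homogeneous.
\begin{itemize}
\item[(a)] If $U\cdot\xi$ has finite width, and $\xi$ vanishes on $M_{\ge j}$ or
on $M_{\le j}$ for some $j$, then $\xi=0$.
\item[(b)] For each $w'$ there is $\ell=\ell(w')$, independent of $M,M',\xi$,
with the following property. If $\dim U_s\cdot\xi\le w'$ for all $s\le\ell$, and
$\xi$ vanishes on a window of length $\ell$, then $\xi=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By transposition we may assume that $\xi\ne0$ vanishes on $M_{\ge j}$. Let
$Q^{(i)}$ be the submodule of $U\cdot\xi$ consisting of the maps which vanish on
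$M_{\ge i}$. Then $Q^{(j)}=U\cdot\xi$ and $\bigcap_iQ^{(i)}=0$. Evaluation on
$M_{i-1}$ embeds $Q^{(i)}/Q^{(i-1)}$ in a finite direct sum of shifts of $M'$.
By~\eqref{eq:chain} there is $i$ with $Q^{(i)}\ne0=Q^{(i-1)}$. Hence there are a
nonzero submodule $Q$ of $Q^{(i)}$ and a vector $v\in M_{i-1}$ such that
$\eta\mapsto\eta(v)$ embeds $Q$ in $M'$. Its image contains a tail.

Through this embedding, evaluation $\eta\mapsto\eta(v')$ at any $v'\in M$ becomes
a germ $M'\to M'$. We obtain a homomorphism of $L$-modules from $M$ to the space
of such germs. It annihilates $M_{\ge i}$, so its image lies in $\cC(M')$. It does
not annihilate $v$, so by uniformity it is injective on $M_{<i-r}$. This
contradicts Lemma~\ref{lem:small}.

(b) Take counterexamples for $\ell\to\infty$, shifted so that $\xi$ has degree
zero. Centre each at a component where $\xi$ is nonzero and which is adjacent to
a zero window of length $\ell$. The limit contradicts~(a).
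\end{proof}

The next lemma allows us to specialize such operators without losing them.

\begin{lemma}\label{lem:valuation}
For each $w'$ there is $J$ with the following property. Let $R\supseteq\F$ be a
valuation ring with algebraically closed field of fractions $\Omega$. Let $M,M'$
be graded $L$-modules over $R$, with free components of finite rank, whose
reductions $\bar M,\bar M'$ belong to $\cX$. Let
$\xi\in\Hom(M_\Omega,M'_\Omega)$ be homogeneous, with $U\cdot\xi$ of width at most
$w'$. Let $|\xi_j|$ be the largest absolute value of an entry of the matrix of
$\xi$ on $M_j$. Then $|\xi_j|$ attains its supremum on every window of length
$J$.
\end{lemma}

\begin{proof}
Assume that $\xi$ has degree zero. Call $j$ an \emph{$n$-record} if
$|\xi_j|>|\xi_i|$ whenever $j-n\le i<j$. It suffices to bound the $n$ for which
$n$-records can occur, since transposition gives the corresponding statement in
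the opposite direction.

There is $\ell$ such that every $\ell$-record $j$ is followed by some
$j'\le j+\ell$ with $|\xi_{j'}|>|\xi_j|$. Otherwise we could scale $\xi$ to have
$|\xi_j|=1$, and reduce it on the degrees from $j-\ell$ to $j+\ell$. The
reduction is nonzero at $j$ and zero below $j$. Bounds on ranks of matrices pass
to the reduction, so a limit for $\ell\to\infty$ would contradict
Lemma~\ref{lem:UC}(a).

Thus an $n$-record $j_0$, with $n\ge\ell$, starts a sequence of $n$-records
$j_0<j_1<\dots<j_c$, where $c=dw'$ and $j_c-j_0\le c\ell$. Scale the matrix
$\xi_{j_i}$ to have absolute value one, and let $\varphi_i\in\bar M^*$ be a
nonzero row of its reduction. Suppose that $u\in U_s\otimes R$ satisfies
$u\cdot\xi=0$, where $s\le n$. By~\eqref{eq:hopf}, the restriction of
$u\cdot\xi$ to $M_{j_i-s}$ is $\xi_{j_i}\check u$ plus terms of absolute value
less than $|\xi_{j_i}|$. Hence the reduction of $u$ annihilates every
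$\varphi_i$. These reductions form a subspace of codimension at most $w'$. So
$\dim U_s(\varphi_0,\dots,\varphi_c)\le w'$ for all $s\le n$.

If $n$ can be arbitrarily large, pass to a limit centred at $j_0$. We obtain
$c+1$ distinct shifts of a member of $\cX$, and a submodule of width at most $w'$
of their direct sum with all projections nonzero. The summands are just infinite
and not periodic, so their germs are pairwise non-isomorphic. Therefore the
submodule contains a tail of the direct sum, against~\eqref{eq:chain}.
\end{proof}

\section{Operators of negative degree}\label{sec:negative}

For $M,M'\in\cX$ let $\Xi(M,M')$ be the set of the homogeneous
$\xi\in\Hom(M,M')$ such that $U\cdot\xi$ has width at most $w$. Its span
$\fN(M,M')$ is an $L$-module. We write $\fN(M)$ for $\fN(M,M)$, and note that
$L\subseteq\fN(M)$.

\begin{lemma}\label{lem:finite}
The width of $\fN(M,M')$ is bounded independently of $M$ and $M'$.
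\end{lemma}

\begin{proof}
By shifting we need only consider degree zero. Let $k$ be the field of scalars,
let $\ell=\ell(w)$, and let $J$ be given by Lemma~\ref{lem:valuation} for $w'=w$.
Let $D$ be a window of $M$ of length at least $2\ell$, $J$ and $\ell(2w)$.

Take $\xi\in\Xi(M_E,M'_E)$ of degree zero, for an algebraically closed extension
$E$ of $k$. We claim that its matrix entries span a finite-dimensional $k$-space.
Let $E_0$ be the field generated over $k$ by the entries of $\xi$ on $D$. By
Lemma~\ref{lem:UC}(b), for $s\le\ell$ the annihilator of $\xi$ in $U_s\otimes E$
is determined by linear equations over $E_0$. By the same lemma, $\xi$ is the only
map which is annihilated by these subspaces and has the given restriction to $D$.
Being the unique solution of a linear system over $E_0$, it has all its entries
in $E_0$. Choose a normal projective variety over $k$ with function field $E_0$.
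By Lemma~\ref{lem:valuation}, the poles of all entries are bounded by one
divisor, determined by the finitely many entries on $D$. The claim follows.

Now consider the restrictions to $D$ of the elements of degree zero in
$\Xi(M,M')$. Their Zariski closure has finitely many irreducible components. For
each component $Z$, a suitable limit of those elements is a map $\xi$ as above
whose restriction to $D$ is a generic point of $Z$. By the claim, $\xi$ lies in
$P\otimes E$ for a finite-dimensional subspace $P$ of $\Hom(M,M')$. Suppose that
$\xi'\in\Xi(M,M')$ has its restriction in $Z$. Some valuation of $E$, trivial on
$k$, specializes the restriction of $\xi$ to that of $\xi'$. By
Lemma~\ref{lem:valuation} all entries of $\xi$ are integral. The reduction
$\bar\xi$ generates a module of width at most $w$ and agrees with $\xi'$ on $D$.
So $\bar\xi=\xi'$ by Lemma~\ref{lem:UC}(b), whence $\xi'\in P$. Thus
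$\fN(M,M')_0$ has finite dimension.

Finally, $n$ independent elements of degree zero in $\Xi(M,M')$ remain independent
on every window of length $\ell(nw)$, and hence in limits. If the dimensions were
unbounded, a limit would have $\fN(M,M')_0$ of infinite dimension.
\end{proof}

\begin{prop}\label{prop:negative}
There are $M\in\cX$ and a graded Lie subalgebra $\g$ of $\End(M)$ which has finite
width, contains $L$, is closed under $p$-th powers, and is nonzero in infinitely
many negative degrees.
\end{prop}

\begin{proof}
As we have just seen, independent elements of $\fN(M)$ stay independent in limits.
So the bounded quantity $\sum_n2^{-|n|}\dim\fN(M)_n$ attains its supremum at some
$M\in\cX$, defined over a field $k$. For any limit $\bar M$ of shifts of this $M$,
possibly with extended scalars, the limits of the elements of $\Xi(M,M)$ then span
$\fN(\bar M)$.

Fix a non-principal ultrafilter on the positive integers. Take limits over pairs
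$(b,c)$, letting first $c$ and then $b$ tend to infinity along it. Let $\Omega$ be
the resulting ultrapower of $k$, and $M',M''$ the limits of $M[b],M[c]$. These
modules are defined over the subfields $k',k''$ of $\Omega$ given by functions of
$b$ alone and of $c$ alone. The two subfields are linearly disjoint over $k$, and
each is a copy of the single ultrapower $k_1$ of $k$. Multiplication
$k'\otimes_kk''\to k_1$ therefore extends to a place of $\Omega$. Under this place
$M'$ and $M''$ reduce to the same module $\bar M$, namely the limit of the $M[b]$
with extended scalars.

Let $Q\subseteq\End(M)$ be a submodule of width at most $w$. An element of
$Q_{c-b+n}$ is a map $M[b]\to M[c]$ of degree $n$. The limits of such maps form a
submodule $Q^\sharp$ of $\Hom(M',M'')$, of width at most $w$. The reductions of its
integral elements form a submodule $\bar Q$ of $\End(\bar M)$, again of width at
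most $w$. In particular $\bar Q\subseteq\fN(\bar M)$.

Take $Q=L$. By Lemma~\ref{lem:UC}(b), a nonzero homogeneous element of $L$ is
nonzero on every window of length $\ell(w)$. So $L^\sharp$ has no zero window of
length $d$. By Lemma~\ref{lem:valuation}, every nonzero homogeneous element of
$L^\sharp$ has an integral multiple with nonzero reduction. So $\bar L$ has no zero
window of length $d$ either, in positive or negative degrees.

Let $\xi\in\Xi(M,M)$ and $Q=U\cdot\xi$. The limits $\xi',\xi''$ of $\xi$ on
$M',M''$ have the same reduction $\bar\xi$. Since $[L,\xi]\subseteq Q$, for every
integral $a\in L^\sharp$ the map $a\xi'-\xi''a$ is an integral element of
$Q^\sharp$. Reducing, we find $[\bar a,\bar\xi]\in\fN(\bar M)$. The $\bar\xi$ span
$\fN(\bar M)$, and so $\bar L$ normalizes $\fN(\bar M)$.

Let $\g$ be the normalizer of $\fN(\bar M)$ in $\End(\bar M)$. It contains $L$ and
$\bar L$, and is closed under $p$-th powers. Commutation with the generators of $L$
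maps $\g$ into a finite sum of shifts of $\fN(\bar M)$. The kernel consists of
scalars, because $\bar M$ is just infinite and not periodic. Hence $\g$ has finite
width, and $\bar M$ is the required module.
\end{proof}

Fix such $M$ and $\g$, over a field $k$. By Lemma~\ref{lem:UC}(b) there is $\ell$
such that every nonzero homogeneous element of $\g$ is nonzero on every window of
length $\ell$. Let $\fI^{(n)}$ be the ideal of $\g$ generated by $L_{\ge n}$, and
set $\fI=\bigcap_n\fI^{(n)}$.

We use two classical facts in the next proof. The first follows from Rosenlicht's
theorem~\cite{Ros} by Noetherian induction: the orbits of an algebraic group on a
variety are the fibres of a constructible map to an affine space. The second is
Jacobson's form of Engel's theorem~\cite[Chapter~VIII]{Jac}: in an Artinian ring, a
set of nilpotent elements which is closed under commutators generates a nilpotent
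subring. The recursive construction of a module from a local part is modelled
on~\cite{Kac}.

\begin{lemma}\label{lem:nonnil}
The ideal $\fI$ contains homogeneous elements $x_+$ and $x_-$, of positive and
negative degree, which are not nilpotent on $M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:small}, a nonzero homogeneous element of $\g$ of very negative
degree commutes with no tail of $L$. As $L_{\ge n}$ is finitely generated,
$\fI^{(n)}$ contains such elements of arbitrarily negative degree. Each of them
generates an $L$-module of infinite dimension. Hence $\fI^{(n)}$ has no zero window
of length $d$, and neither has $\fI$.

Set $e=r+\ell+d$. We claim that no window of $\fI$ of length $e$ annihilates a
nonzero homogeneous $v\in M$. Otherwise choose a nonzero homogeneous $\eta$ in one
of the first $d$ components of the window. By~\eqref{eq:hopf}, $\eta$ annihilates
$U_sv$ for all $s<r+\ell$. By uniformity $\eta$ vanishes on a window of length
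$\ell$, which is impossible. The same argument applies to $M^*$. Put
\[
\mathfrak l_\pm=\bigoplus_{i=1}^e\fI_{\pm i},\qquad
\mathfrak l=\mathfrak l_-\oplus\fI_0\oplus\mathfrak l_+.
\]
Then neither $\mathfrak l_+$ nor $\mathfrak l_-$ annihilates a nonzero vector, and
$\mathfrak l_+M=M=\mathfrak l_-M$. These properties hold in all limits of shifts of
$M$.

For any such limit $M'$, the action of $\mathfrak l$ within a window of length $2e$
determines its action on $M'$ up to isomorphism. In fact, $M'_n$ can be identified
with the image of the map
\[
\bigoplus_{i=1}^e\fI_i\otimes M'_{n-i}\longrightarrow
\bigoplus_{j=1}^e\Hom_k(\fI_{-j},M'_{n-j}),\qquad
\xi\otimes v\longmapsto\bigl(\eta\mapsto[\eta,\xi]v+\xi\eta v\bigr).
\]
This map depends only on the preceding $2e$ components. It determines the action of
$\mathfrak l_+$ into $M'_n$, that of $\mathfrak l_-$ out of $M'_n$, and that of
$\fI_0$ on $M'_n$. A symmetric construction works downwards. Both constructions
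respect fields of definition.

The actions of $\mathfrak l$ within the degrees $1,\dots,2e$ are points of finitely
many affine spaces, and their isomorphism classes are orbits under change of basis.
Let $t(M')$ be the value at $M'$ of a constructible map, defined over $k$, whose
fibres are those orbits. Let $Z$ be the Zariski closure of the points $t(M[j])$.
Choose a limit $M'$ such that $t(M')$ is a generic point of a component of $Z$ of
largest dimension. Each point $t(M'[j])$ lies in $Z$, and $M'$ can be defined over
the algebraic closure of $k(t(M'[j]))$. Hence this algebraic closure $\Omega$ is
independent of $j$, and each $t(M'[j])$ is a generic point of a component of $Z$.
Two of them, with distinct values of $j$, belong to the same component. So they are
conjugate under an automorphism $\sigma$ of $\Omega$ over $k$.

It follows that $M'$, taken over $\Omega$, has a $\sigma$-semilinear bijection
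$\Theta$ of nonzero degree which commutes with $\mathfrak l$. Then $M'$ is free of
finite rank over the Ore domain $\Omega[\Theta^{\pm1};\sigma]$. Therefore the ring
generated by the action of $\mathfrak l$ embeds in a matrix ring over a division
ring. The Lie algebras generated by $\mathfrak l_+$ and by $\mathfrak l_-$ do not
act nilpotently on $M'$. By Jacobson's theorem each contains a homogeneous element
which is not nilpotent on $M'$, and hence is not nilpotent on $M$.
\end{proof}

\section{A finite-dimensional representation}\label{sec:rep}

We now produce commuting elements of $\g$ by truncating the $p$-th powers of
$x=x_++x_-$. The device is borrowed from the construction of Lax
equations~\cite{Adl}, and the use of a spectral curve goes back to~\cite{BC}.

Write $z^+$ for the sum of the components of positive degree of $z\in\g$. If $z$
commutes with $x$, then $[x,z^+]=-[x,z-z^+]$ has all its components in degrees
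between $\deg x_-$ and $\deg x_+$. These degrees form a window of finite dimension.
Hence some nontrivial linear combination $z$ of the powers $x^{p^j}$ satisfies
$[x,z^+]=0$. Put $y=z^+$ and $y'=z-y$. Then $y$ commutes with $z$, and so with $y'$.
Because $\g_0$ has finite dimension, the component of degree zero of $y'$ is a root
of a nonzero $p$-polynomial $g$. Replace $y'$ with $g(y')$.

Thus $y$ and $y'$ are commuting elements of $\g$, the former with components of
positive degree only and the latter with components of negative degree only. The
top component of $y$ is a nonzero multiple of a power of $x_+$. The bottom
component of $y'$ is a nonzero multiple of a power of $x_-$. Moreover, $y$ lies in
the restricted subalgebra generated by $x_+$ and $x_-$, because that subalgebra is
graded.

The argument for the next lemma is in the spirit of Posner's theorem on products of
derivations~\cite{Pos}.

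\begin{lemma}\label{lem:posner}
The product of the actions of $y$ and $y'$ is not nilpotent on at least one of the
$\g$-modules $M$ and $\g$.
\end{lemma}

\begin{proof}
Otherwise suitable powers $Y=y^{p^j}$ and $Y'=(y')^{p^j}$ satisfy $YY'=0$ and
$[Y,[Y',a]]=0$ for all $a\in\g$. This gives $YaY'+Y'aY=0$, whence $Y^2aY'=0$.
Replacing $Y$ with $Y^p$ we have $Y\g Y'=0$, and so $[Y,a]Y'=0$ for all $a\in\g$.
Now
\[
Ya_1\cdots a_nY'=\sum_ia_1\cdots[Y,a_i]\cdots a_nY'.
\]
Moving $[Y,a_i]$ to the right expresses each term through products with $n-1$
factors from $\g$ before $Y'$. By induction $Y^{n+1}uY'=0$ for every product $u$ of
at most $n$ elements of $\g$.

Let $\eta\ne0$ be the top component of $Y'$. Taking top components shows that some
power of $x_+$ annihilates $U_s\eta M$ for all $s<r+\ell$. These subspaces span $M$,
because $\eta$ is nonzero on every window of length $\ell$ and $M$ is $r$-uniform.
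This contradicts Lemma~\ref{lem:nonnil}.
\end{proof}

\begin{prop}\label{prop:rep}
Over some algebraically closed extension of $k$, the restricted Lie algebra $\g$ has
a finite-dimensional restricted representation, not necessarily graded, in which $y$
acts nontrivially.
\end{prop}

\begin{proof}
Start with the module given by Lemma~\ref{lem:posner}, pass to a limit, and enlarge
$k$ accordingly. We obtain a graded restricted $\g$-module $W$ of finite width,
containing a vector which is not annihilated by any power of $yy'$. The polynomial
ring $A=k[s,s']$ acts on $W$ and on $\g$ through $y$ and $y'$. Here submodules over
$A$ need not be graded.

The polynomials of degree at most $n$ map a homogeneous vector into a space of
dimension $O(n)$, with a constant independent of the vector. This has two
consequences. First, every homogeneous element of $W$ or $\g$ is annihilated by a
nonzero polynomial of degree at most some constant $n_0$. Second, by comparison with
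Hilbert polynomials, the lengths of the localizations of $W$ and $\g$ at the primes
of height one have finite sum. The only possible eigenvalue of $y$ or $y'$ is zero,
for reasons of degree. Hence both modules are supported on a set $\Sigma$ which is a
finite union of irreducible plane curves and the origin.

By the choice of $W$, some vector $v\in W$ has as its annihilator the prime ideal
$\mathfrak p$ of a curve $\Gamma$ on which $ss'\ne0$. We claim that $\Gamma$ is not a
coset of a subgroup of the additive group of the plane. Otherwise it is isomorphic
with the affine line. The function $s'$ is not constant on it, so $Av$ is a finitely
generated $k[s']$-module. Then the degrees occurring in $Av$ are bounded above, and
a power of $y$ annihilates $v$, a contradiction.

Let $E$ be an algebraic closure of $k(\Gamma)$, and $\lambda\in E^2$ the generic
point of $\Gamma$. If $\Gamma_1$ and $\Gamma_2$ are irreducible curves defined over
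$k$, then
\begin{equation}\label{eq:curves}
\Gamma_1\ne\lambda-\Gamma_2.
\end{equation}
Indeed, equality would persist for every point of $\Gamma$ in place of $\lambda$.
Then $\Gamma-\Gamma$ would stabilize $\Gamma_2$, and $\Gamma$ would be a coset. In
particular, the set $\Delta=\Sigma\cap(\lambda-\Sigma)$ is finite.

Since $W_{\mathfrak p}$ is nonzero of finite length, there is a nonzero functional
$\varphi\colon W_E\to E$ with $\varphi(Pv)=P(\lambda)\varphi(v)$ for all $P\in A$ and
$v\in W_E$. Consider the pairing
\[
B\colon\g_E\times W_E\to E,\qquad B(a,v)=\varphi(av).
\]
It satisfies $B(Pa,v)=B(a,P^\iota v)$ for $P\in A_E$, where
$P^\iota(\mu)=P(\lambda-\mu)$. We show that it has finite rank.

For homogeneous $a\in\g$ and $v\in W$, consider the ideal of the $P\in A_E$ such that
$B(PA_Ea,v)=0$. It contains the annihilator of $a$, and the image under $\iota$ of
the annihilator of $v$. So its zeros lie in $\Delta$. It also contains two
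polynomials of degree at most $n_0$ which are coprime, by~\eqref{eq:curves}. By
B\'ezout's theorem its codimension is at most $n=n_0^2$. Therefore it contains
$\prod_{\mu\in\Delta}\m_\mu^n$, where $\m_\mu$ is the maximal ideal of $\mu$. This
product does not depend on $a$ and $v$. It follows that $B$ is a sum, over
$\mu\in\Delta$, of pairings between
\[
\g_E/\m_\mu^n\g_E\qquad\text{and}\qquad W_E/\m_{\lambda-\mu}^nW_E.
\]
At least one of the points $\mu$ and $\lambda-\mu$ is not defined over $k$. Its ideal
meets $A$ in a prime of height at most one, at which our modules have finite length.
The corresponding quotient therefore has finite dimension. Thus $B$ has finite rank.

This means that the annihilator of $\varphi$ in $\g_E$ has finite codimension. Let
$a_1,\dots,a_c$ span a complement. Since $W$ is restricted, the $\g_E$-module
generated by $\varphi$ in the full dual of $W_E$ is spanned by the elements
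$a_1^{\alpha_1}\cdots a_c^{\alpha_c}\varphi$ with $0\le\alpha_i<p$. So it has finite
dimension, and $y$ multiplies $\varphi$ by the nonzero scalar $-s(\lambda)$.
\end{proof}

Let $X$ be the module given by Proposition~\ref{prop:rep}, over a field $E$. If a
tail of $L$ annihilated $X$, then so would $\fI$, and hence so would $x_+$, $x_-$ and
$y$. Therefore no nonzero homogeneous element of $L_E$ annihilates $X$. Letting
$a\in L_i$ act as $a\otimes t^i$ makes $X\otimes E[t]$ a faithful module,
against~\eqref{eq:nonlinear}. Thus Hypothesis~(H) is never satisfied.

We now drop that hypothesis. By Proposition~\ref{prop:reduction}, a non-periodic $L$
has a virtual centroid of infinite dimension. Propositions~\ref{prop:periodic}
and~\ref{prop:block} then give the two cases below. In the second case some tail has
a nonzero nilpotent ideal of infinite codimension, so $L$ is not hereditarily just
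infinite. This proves our main result.

\begin{theorem}\label{thm:main}
Let $L$ be a just infinite graded Lie algebra of finite width over a field of
characteristic $p>0$. Then one of the following holds.
\begin{itemize}
\item[(i)] The algebra $L$ is periodic. It is commensurable with a loop algebra of a
finite-dimensional Lie algebra, which is abelian or has the form
$S\otimes\cO(m;\one)$ with $S$ simple and $m\ge0$.
\item[(ii)] The algebra $L$ is not periodic. For every $m$ it is commensurable with
$S_m\otimes\cO(m;\one)$, where $S_m$ is a graded Lie algebra and the indeterminates
have negative degrees.
\end{itemize}
If $L$ is hereditarily just infinite, then it is commensurable with a loop algebra of
a finite-dimensional simple Lie algebra.
\end{theorem}

\begin{rem}
Over an algebraically closed field of characteristic $p>3$, the simple algebra in the
last assertion is of classical, Cartan or Melikian type~\cite{Str}. For $p=2,3$ the
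theorem holds as stated, but the finite-dimensional simple algebras have not been
classified. We do not determine which cyclic gradings give algebras of a prescribed
width.
\end{rem}

\section{Thin Lie algebras and pro-$p$ groups}\label{sec:thin}

Following~\cite{GM}, a graded Lie algebra generated by a finite-dimensional $L_1$ is
\emph{ideally $r$-constrained} if every nonzero graded ideal lies between $L_{\ge i}$
and $L_{\ge i+r}$ for some $i$. If it has infinite dimension, it is just infinite of
finite width. Thin Lie algebras have $r=1$ and $\dim L_1=2$. The last assertion of
the next theorem uses an idea from the coclass theory of restricted Lie
algebras~\cite{RS}.

\begin{theorem}\label{thm:thin}
Let $L$ be an infinite-dimensional ideally $r$-constrained Lie algebra, for example a
thin Lie algebra, over a field $\F$ of characteristic $p>0$. Then $L$ is periodic, or
there is a finite extension $K$ of $\F$ with the following property. For all large
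$m$, the algebra $L$ is commensurable with $S_m\otimes_\F\cO(m;\one)$, where $S_m$ is
a Lie algebra over $K$ which, after an extension of scalars, is an ideal of
codimension one in a Lie algebra of maximal class.

The second case is impossible if $(\ad a)^{p^j}$ agrees on a tail with an inner
derivation whenever $a$ is homogeneous and $p^j\deg a$ is large.
\end{theorem}

\begin{proof}
Suppose that $L$ is not periodic, and use the notation of
Proposition~\ref{prop:block}. Take $m$ so large that the socle $Kz$ of $\cO_m$ has
degree $-e$ with $e\ge2r$. We work in large degrees throughout. The algebra $H$ acts
on $S$ by derivations of positive degree. For an $H$-submodule $S'$ of $S$, the
subspace $\theta^{-1}(S'\otimes\cO_m)$ is an ideal of $L$,
by~\eqref{eq:straight} and~\eqref{eq:taylor}.

Let $S'$ be generated by a nonzero $s\in S_n$. The corresponding ideal contains
$s\otimes z$, of degree $n-e$, and hence contains $L_{\ge n-e+r}$. So $S'$ contains
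$S_{\ge n-e+r}$. It follows that a tail of $S$ has a homogeneous $K$-basis
$s_1,s_2,\dots$, with degrees $n_i$ such that $n_{i+1}-n_i>e-r$, and that
$s_{i+1}\in Hs_i$. Since $L$ has no zero components, we also have
$n_{i+1}-n_i\le e+1$. Therefore the finite-dimensional space $H_{\le e+1}$ maps $s_i$
onto $Ks_{i+1}$, for every $i$. Let $x$ be a combination of a basis of $H_{\le e+1}$
with indeterminate coefficients. Then $xs_i$ is a nonzero multiple of $s_{i+1}$ for
every $i$. Hence the extension of our tail of $S$ by the derivation $x$ has maximal
class.

Under the last hypothesis of the theorem, for large $j$ the power $x^{p^j}$ agrees on
a tail with $\ad v$, where $v$ has components of large degree only. As $x$ commutes
with its powers, $xv$ centralizes a tail, and so $xv=0$. Then $x\pi(v)=0$, whence
$\pi(v)=0$. So $x^{p^j}$ annihilates a tail of $S$, although $x$ is injective there.
This is a contradiction.
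\end{proof}

Let $G$ be a pro-$p$ group with lower central series $(\gamma_i)$. It has
\emph{finite width} if the indices $|\gamma_i:\gamma_{i+1}|$ are bounded. It has
\emph{obliquity zero} if every open normal subgroup lies between two consecutive
terms $\gamma_i$, see~\cite{KLP}. Thin pro-$p$ groups, such as the Nottingham group
for odd $p$, have both properties.

\begin{theorem}\label{thm:groups}
Let $G$ be a pro-$p$ group of finite width and obliquity zero which is not $p$-adic
analytic. Then the graded Lie ring $\bigoplus_i\gamma_i/\gamma_{i+1}$ is commensurable
with a loop algebra of a finite-dimensional Lie algebra over $\F_p$. In particular,
the sequence $|\gamma_i:\gamma_{i+1}|$ is eventually periodic, and the sum
$\sum_N|G:N|^{-s}$ over the open normal subgroups of $G$ is a rational function of
$p^{-s}$.
\end{theorem}

\begin{proof}
Subgroups are understood to be closed. We first show that
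$\gamma_n^p\le\gamma_{pn-1}$ for all $n$. If this fails for some $n$, put $c=pn-1$.
Obliquity zero gives $\gamma_c\le\gamma_n^p\gamma_{c+1}$. Hall's collection formula
gives $[\gamma_i^p,G]\le\gamma_{i+1}^p\gamma_{pi+1}$. By induction,
$\gamma_{c+j}\le\gamma_{n+j}^p\gamma_{c+j+1}$ for all $j\ge0$, and hence
$\gamma_{c+j}\le\gamma_{n+j}^p$. Since $G$ has finite width, the number of generators
of $\gamma_i$ is then bounded. By the results of Lubotzky and Mann, some $\gamma_i$ is
powerful, and so $G$ is $p$-adic analytic (see~\cite[Chapters~3 and~8]{DDMS}). This
contradicts our assumption.

Thus $\gamma_i/\gamma_{2i-1}$ is elementary abelian. Let $i\ge3$ and
$u\in\gamma_i\setminus\gamma_{i+1}$. The normal subgroup
$\langle u\rangle[u,G]\gamma_{i+2}$ contains $\gamma_{i+1}$, and
$u^p\in\gamma_{i+2}$. Hence $[u,G]\gamma_{i+2}=\gamma_{i+1}$. Let $L$ be the quotient
of $\bigoplus_i\gamma_i/\gamma_{i+1}$ by its largest finite graded ideal, which lies
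in degrees one and two. Then $L$ is an ideally $3$-constrained Lie algebra over
$\F_p$. It suffices to show that $L$ is periodic, and by
Proposition~\ref{prop:periodic} we may assume that it is not virtually abelian.

Let $u\in\gamma_n$ represent $a\in L_n$. If $p^jn$ is large then $u^{p^j}\in\gamma_3$.
On each $\F_pG$-module $\gamma_i/\gamma_{2i-1}$ we have $u^{p^j}-1=(u-1)^{p^j}$, and
this operator raises degrees by at least $p^jn$. No nonzero element of $L$ centralizes
a tail, and so $u^{p^j}\in\gamma_{p^jn}$. Comparing leading terms for large $i$ shows
that $(\ad a)^{p^j}$ agrees on a tail with an inner derivation. By
Theorem~\ref{thm:thin}, $L$ is periodic.

The assertion on open normal subgroups follows, because those between $\gamma_i$ and
$\gamma_{i+1}$ correspond to the subgroups of $\gamma_i/\gamma_{i+1}$.
\end{proof}

\begin{rem}
The question of periodicity makes sense for all pro-$p$ groups of finite obliquity,
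see~\cite{BGJMS}. We have not settled it in that generality. The argument above needs
the graded Lie algebra to be ideally $r$-constrained modulo a finite ideal, and we have
proved this only for obliquity zero.
\end{rem}

\end{document}
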